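\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem*{theorA}{Theorem~A}
\newtheorem*{theorB}{Theorem~B}
\newtheorem*{theorC}{Theorem~C}
\newtheorem*{theorD}{Theorem~D}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{definition}[theor]{Definition}
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{rem}[theor]{Remark}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\Z{{\mathbb Z}}
\def\Prob{{\mathbb P}}
\def\Exp{{\mathbb E}}
\def\ii{{\bf i}}
\def\Err{{\mathcal E}}
\def\M{{\mathcal M}}
\def\mom{{\mathsf m}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\LCD}{LCD}

\title[Optimal no-gaps delocalization]{Optimal no-gaps delocalization of eigenvectors of random non-Hermitian matrices}
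\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be an $n\times n$ matrix with i.i.d.\ centered subgaussian entries of unit variance.
We prove that, with probability at least $1-n^{-1}$ and for all $m\in[C\log n,n]$,
$$
\min_{|I|=m}\|v_I\|_2\asymp (m/n)^{3/2}
$$
for every real unit eigenvector $v$ when $A$ is real, and
$$
\min_{|I|=m}\|v_I\|_2\asymp m/n
$$
for every unit eigenvector $v$ when the entries have i.i.d.\ real and imaginary parts.
This confirms a conjecture of Lytova and Tikhomirov, who obtained the lower bounds up to polylogarithmic factors.
We also prove small ball estimates of the Gaussian order for every $m\geq 1$,
and find the correct order for non-real eigenvectors of real matrices.

These results follow from one comparison theorem. Up to errors $e^{-n^c}$, the expected number of
eigenvalue--eigenvector pairs of $A$ in an arbitrary set is at most a constant times the corresponding number for a Gaussian matrix.
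\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Definitions and earlier results}

Let $\xi$ be a real random variable with mean zero and variance one which is {\it $K$--subgaussian}, that is,
$(\Exp|\xi|^p)^{1/p}\leq K\sqrt p$ for $p\geq1$. Let $\xi'$ be an independent copy of $\xi$.
We study the $n\times n$ matrix $A$ whose entries are independent copies of $\xi$ (the {\it real case}, $\F=\R$)
or of $(\xi+\ii\xi')/\sqrt2$ (the {\it complex case}, $\F=\C$).
When $\xi$ is Gaussian, this is the {\it Ginibre matrix}, denoted by $G$.
An {\it eigenpair} of $A$ is a pair $(z,v)$ with $Av=zv$ and $\|v\|_2=1$.
We write $v_1^*\geq\dots\geq v_n^*$ for the ordered moduli of the coordinates of $v$, so that $v^*_{n-k+1}$ is the $k$--th smallest.

Eigenvectors of $A$ are expected to resemble those of $G$, whose distribution is rotation invariant.
For the largest coordinate, Rudelson and Vershynin \cite{RVsup} proved this up to a power of $\log n$,
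and Cipolloni and Landon \cite{CL} obtained the optimal bound $C\sqrt{\log n/n}$.
Asymptotic Gaussianity of finitely many coordinates was studied in \cite{DYYY,Osman}.

Lower bounds for the small coordinates are known as {\it no-gaps delocalization}.
The first such bounds, valid for a wide class of matrices, are due to Rudelson and Vershynin \cite{RVgaps}.
Luh and O'Rourke \cite{LO} improved them to $v^*_{n-k+1}\geq ck^{3/2}/n^2$ for real eigenvectors in the real case
and $v^*_{n-k+1}\geq ck/n^{3/2}$ in the complex case, for $k\geq\log^2n$.
They also treated smaller $k$; for $k=1$ their bounds are of order $n^{-3}$ and $n^{-5/2}\log^{-2}n$, respectively.
In the same two settings, Lytova and Tikhomirov \cite{LT} proved that
$$
v^*_{n-k+1}\geq\frac{k}{n^{3/2}\log^Cn}\qquad\text{and}\qquad v^*_{n-k+1}\geq\frac{\sqrt k}{n\log^Cn},\qquad \log^Cn\leq k\leq n/2,
$$
with probability at least $1-e^{-\log^2n}$. To our knowledge, these estimates have not been improved since.
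It is conjectured in \cite[Section~1.1]{LT} that the factors $\log^Cn$ in the denominators
can be replaced by constants, for all $k\geq C\log n$.

The same paper asks what happens to non-real eigenvectors of real matrices, and predicts that the answer
depends on the position of the eigenvalue. For Gaussian matrices, Benigni, Coste and Dubach \cite{BCD}
have recently described such a dependence for inverse participation ratios.

\subsection{Existing methods: submatrices, test projections, resolvents}

The arguments of \cite{RVgaps,LO} bound the smallest singular value of every submatrix of $A-z$ with $k$ columns removed.
As explained in \cite{LT}, this necessarily loses a power of $k/n$.
The test projections of \cite{LT} examine $N\geq\log^2n$ coordinates at a time and lose a power of $N$ per coordinate,
which produces the logarithmic factors.
Both methods also take a union bound over a fine net of values of $z$, and its polynomial cost matters when $k\ll\log n$.
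The resolvent methods of \cite{CL,DYYY,Osman} control large coordinates, or a few coordinates in the sense of weak convergence.
The events considered here involve all coordinates at very small scales.

\subsection{Main results}

In the statements below, $C,c>0$ depend only on $K$, and $n\geq C$.

\begin{theorA}
In the real case, for all $1\leq k\leq n/2$ and $t>0$,
$$
\Prob\Big\{v^*_{n-k+1}\leq\frac{tk}{n^{3/2}}\text{ for some real unit eigenvector $v$ of $A$}\Big\}\leq \sqrt n\,(Ct)^k+e^{-n^c}.
$$
\end{theorA}

\begin{theorB}
In the complex case, for all $1\leq k\leq n/2$ and $t>0$,
$$
\Prob\Big\{v^*_{n-k+1}\leq\frac{t\sqrt k}{n}\text{ for some unit eigenvector $v$ of $A$}\Big\}\leq n\,(Ct)^{2k}+e^{-n^c}.
$$
\end{theorB}

Taking $t$ to be a small constant and summing over $k\geq C\log n$ proves the conjecture of \cite{LT}.
Taking $k=1$ shows that the smallest coordinate among all these eigenvectors is of order at least $n^{-2}$ in the real case
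and $n^{-3/2}$ in the complex case.
For $A=G$ and $t\leq1$, the expected numbers of eigenvectors satisfying the two inequalities
are at least $\sqrt n(ct)^k$ and $n(ct)^{2k}$. Thus the main terms have the Gaussian order for every $k$.

The next theorem gives matching upper bounds and covers non-real eigenvectors of real matrices. For a unit vector $v\in\C^n$, put
$$
\rho(v):=\min_{|\zeta|=1}\|\Im(\zeta v)\|_2\in[0,1/\sqrt2].
$$

\begin{theorC}
In the real case, the following statements hold.
\begin{itemize}
\item[(i)] For $m\geq1$, with probability at least $1-Cne^{-cm}-e^{-n^c}$, every unit eigenvector $v$ of $A$ satisfies
$$
c\Big(\frac{k}{n^{3/2}}+\frac{\sqrt{\rho(v)k}}{n}\Big)\leq v^*_{n-k+1}\leq C\Big(\frac{k}{n^{3/2}}+\frac{\sqrt{\rho(v)k}}{n}\Big),
\qquad m\leq k\leq n/2.
$$
\item[(ii)] For $1\leq k\leq n/2$ and $t>0$, the probability that $v^*_{n-k+1}\leq t\sqrt{\rho(v)k}/n$
for some eigenpair $(z,v)$ with $z\notin\R$ is at most $n(Ct)^{2k}+e^{-n^c}$.
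\item[(iii)] For $s\geq1$, with probability at least $1-Cne^{-s^2/2}-e^{-n^c}$, every eigenpair satisfies
$$\rho(v)\geq\frac{|\Im z|}{3(|\Im z|+s)}.$$
\end{itemize}
In the complex case, {\rm(i)} holds with $1$ in place of $\rho(v)$.
\end{theorC}

In particular, with probability at least $1-n^{-1}$ all unit eigenvectors of a real matrix satisfy
$$
\min_{|I|=m}\|v_I\|_2\asymp\Big(\frac mn\Big)^{3/2}+\sqrt{\rho(v)}\,\frac mn,\qquad C\log n\leq m\leq n,
$$
where $v_I=(v_i)_{i\in I}$. The complex order $m/n$ holds as soon as $|\Im z|\geq\sqrt{\log n}$,
although the spectrum fills a disc of radius $\sqrt n$.

We deduce these theorems from a general comparison with the Ginibre matrix.
For a Borel set $\mathcal B\subset\C\times S^{n-1}(\C)$, let $N_A(\mathcal B)$ be the number of eigenvalues $z$ of $A$
for which some eigenpair $(z,v)$ lies in $\mathcal B$.
Let $\mathcal B^+$ consist of all $(z',v')$ such that $|z-z'|+\|v-v'\|_2<e^{-n^c}$ for some $(z,v)\in\mathcal B$.
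In the real case we also require that $z,z'$ be both real or both non-real.

\begin{theorD}
In both the real and the complex case, every Borel set $\mathcal B$ satisfies
$$
\Exp N_A(\mathcal B)\leq C\,\Exp N_G(\mathcal B^+)+e^{-n^c}.
$$
\end{theorD}

Some enlargement of $\mathcal B$ is necessary, since $A$ may take only finitely many values.

\begin{rem}
Theorem~D also transfers exact asymptotics. Suppose that $k/\log n\to\infty$ and $k/n\to0$.
Combining it with Chernoff's inequality for Gaussian order statistics, we get that with high probability
$v^*_{n-k+1}=(1+o(1))\sqrt{\pi/2}\,k/n^{3/2}$ for all real unit eigenvectors in the real case,
and $v^*_{n-k+1}=(1+o(1))\sqrt k/n$ for all unit eigenvectors in the complex case.
\end{rem}

\begin{rem}
The weaker bounds of \cite{LO} have the additive error $e^{-cn}$.
We do not know whether $e^{-n^c}$ can be replaced by $e^{-cn}$ in Theorems~A and~B.
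\end{rem}

\subsection{Overview of the proof}

We add to $A$ a Gaussian matrix multiplied by $e^{-n^\varepsilon}$, so that $A$ acquires a density,
and count eigenpairs by the Kac--Rice formula.
For Gaussian ensembles this computation goes back to \cite{EKS,Edelman}; see \cite{Fyodorov} for a formulation in terms of eigenpairs.
In the complex case, the intensity of eigenpairs at $(z,v)$ is the density of $Av$ at $zv$ times
the conditional expectation of a squared determinant. We compare each factor with its Gaussian counterpart.

The first factor is a product over $n$ rows, so we need a local limit theorem with relative error $O(1/n)$ (Section~\ref{s:llt}).
It holds when $v$ is weakly delocalized and has no arithmetic structure, which we verify in Section~\ref{s:apriori}.

The second factor depends only on the conditional means and covariances of the rows, and is bounded by a weighted sum of permanents.
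The conditional variances differ from $1$ by about $n^{-1/2}$, so cancellation has to be used.
We obtain it from an inequality of Carlen, Lieb and Loss \cite{CLL} and the concavity of $\log\det$ (Section~\ref{s:det}).

For a real eigenvalue of a real matrix, the Kac--Rice formula contains the {\it first} absolute moment of a determinant,
which two moments of the rows do not determine.
We attach to the eigenvector an auxiliary vector, chosen so that the Jacobian becomes a square (Section~\ref{s:KR}).

Finally, the same estimates show that all eigenpairs of the perturbed matrix are well conditioned,
which allows us to remove the perturbation (Section~\ref{s:proofs}).

\section{Preliminaries}\label{s:prelim}

Constants $C,c>0$ depend only on $K$ and may change from line to line, and $n$ is large. We fix $\varepsilon:=10^{-3}$.
An event has {\it overwhelming probability} if it fails with probability at most $e^{-cn^{\varepsilon}}$.
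We freely intersect polynomially many such events.
We write $\|\cdot\|$ and $\|\cdot\|_{HS}$ for the spectral and Hilbert--Schmidt norms, $s_j(\cdot)$ for singular values,
and $|\cdot|$ for the Euclidean norm in spaces of bounded dimension.
The orthogonal projections onto a subspace $F$ and onto $F^\perp$ are $P_F$ and $P_F^\perp$.

Put $d:=2$ in the real case and $d:=1$ in the complex case, and identify $\F^d$ with $\R^2$.
A {\it frame} is a matrix $W\in\F^{n\times d}$ with orthonormal columns; we use the same letter for their span.
The rows of an $n\times d$ matrix $W$ are denoted by $W_j\in\R^2$.

The first lemma is a standard consequence of the Hanson--Wright inequality; see \cite[Sections~2 and~3]{RVHW}.

\begin{lemma}\label{l:HW}
Fix $y\in\C^n$ and a subspace $F\subset\C^n$ of dimension $m$. Let $X$ be a column of $A$, and let $B$ consist of $m$ columns of $A$.
With probability at least $1-Ce^{-cm}$,
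$$
\|P_FX\|_2\leq C\sqrt m,\qquad \|P_F(X+y)\|_2\geq c\sqrt m,\qquad \|P_FB\|\leq C\sqrt m.
$$
In particular, there is $L=L(K)$ such that $\|A\|\leq L\sqrt n$ with overwhelming probability.
\end{lemma}

\begin{lemma}\label{l:count}
Fix $z\in\C$ and $n^\varepsilon\leq k\leq n/2$. With overwhelming probability,
at most $Ck$ singular values of $A-z$ lie in $[0,k/\sqrt n]$.
\end{lemma}
\begin{proof}
Delete $\lceil k\rceil$ columns of $A-z$ and call the result $B$.
By Lemma~\ref{l:HW}, with overwhelming probability each column of $B$ is at distance at least $c\sqrt k$ from the span of the others.
The sum of the inverse squares of these distances equals $\sum_js_j(B)^{-2}$ (the negative second moment identity \cite{TV}).
Thus $\sum_js_j(B)^{-2}\leq Cn/k$, and at most $Ck$ of the $s_j(B)$ lie in $[0,k/\sqrt n]$.
By interlacing, restoring the deleted columns adds at most $\lceil k\rceil$ to this count.
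\end{proof}

For a square matrix $B$, a number $\tau>0$ and a subspace $E$, there is a subspace $\mathcal R=\mathcal R(B,\tau,E)$ such that
\begin{equation}\label{eq:R}
\dim\mathcal R\leq\dim E+|\{j:s_j(B)\leq\tau\}|,\qquad \dist(x,\mathcal R)\leq\tau^{-1}\dist(Bx,E)\quad\text{for all }x.
\end{equation}
Indeed, let $F$ be the span of the right singular vectors with $s_j(B)\leq\tau$, and let $B'$ be the pseudoinverse of $BP_F^\perp$.
Then $x=P_Fx+B'Bx$ and $\|B'\|\leq1/\tau$, so we may take $\mathcal R=F+B'E$.

\medskip

Let $X$ be a row of $A$ and let $W$ be a frame. Then
\begin{equation}\label{eq:S}
\Sigma:=\sqrt{2/d}\,XW=\sum_k\xi_kw_k\in\R^2,\qquad \sum_kw_kw_k^T={\rm I}_2.
\end{equation}
Here the $\xi_k$ are the $n$ or $2n$ copies of $\xi$ that make up $X$.
The $w_k$ are the vectors $W_j$ in the real case, and the vectors $W_j,\ii W_j$ in the complex case.
Let $\mathcal Z$ be $\Z^n$ or $(\Z+\ii\Z)^n$, respectively.
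We use a version of the least common denominator of Rudelson and Vershynin \cite{RVLO,RVrect}:
$$
\LCD(W):=\inf\big\{\|x\|_2:\ x\in W,\ \dist(x,\mathcal Z)<\min(\|x\|_2,n^\varepsilon)\big\}.
$$

\begin{lemma}\label{l:char}
Let $\phi_\theta(t):=\Exp e^{(\theta+\ii t)\xi}/\Exp e^{\theta\xi}$.
If $\theta_k\in[-1,1]$, $r\in\R^2$ and $|r|\leq c\LCD(W)$, then
$$
\prod_k|\phi_{\theta_k}(\langle r,w_k\rangle)|\leq C\exp\big(-c\min(|r|^2,n^{2\varepsilon})\big).
$$
The same holds if one or two factors are omitted.
\end{lemma}
\begin{proof}
By the Paley--Zygmund inequality, the event $\{|\xi-\xi'|\geq1,\ |\xi|,|\xi'|\leq C\}$ has probability at least $c$.
Let $\chi$ be distributed as $|\xi-\xi'|/2\pi$ conditioned on this event.
On the event, the tilting density $e^{\theta(\xi+\xi')}/(\Exp e^{\theta\xi})^2$ is at least $c$.
Since $1-|\phi_\theta(t)|^2$ is the tilted mean of $1-\cos(t(\xi-\xi'))$, we get
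$|\phi_\theta(t)|\leq\exp(-c\,\Exp\dist(\chi t,\Z)^2)$.
Now $\sum_k\dist(\chi\langle r,w_k\rangle,\Z)^2=\dist(x,\mathcal Z)^2$ for a vector $x\in W$ of norm $\chi|r|<\LCD(W)$.
This sum is at least $c\min(|r|^2,n^{2\varepsilon})$, and each of its terms is at most $1$.
\end{proof}

Next we collect some facts about determinants. Let $M$ be a fixed complex square matrix,
and let $\Xi$ have independent centered entries with $\Exp|\Xi_{ij}|^2=V_{ij}$.
Distinct multilinear monomials in the entries of $\Xi$ are orthogonal, so
\begin{equation}\label{eq:per}
\Exp|\det(M+\Xi)|^2=\sum_{|S|=|T|}\per(V_{S,T})\,|\det M_{S^c,T^c}|^2.
\end{equation}
By the Cauchy--Binet formula,
\begin{equation}\label{eq:CB}
\sum_{|S|=|T|}|\det M_{S^c,T^c}|^2\prod_{i\in S}x_i=\det\big(MM^*+\diag(x_i)\big).
\end{equation}
Since $s!=\int_0^\infty x^se^{-x}dx\geq1$, these identities give, for $\tau>0$,
\begin{equation}\label{eq:gaussdet}
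\Exp|\det(M+\tau G)|^2=\int_0^\infty e^{-x}\det(MM^*+\tau^2x)\,dx\geq\det(MM^*+\tau^2).
\end{equation}

\begin{theor}[\cite{CLL}]\label{th:CLL}
Every $s\times s$ matrix $V$ satisfies $|\per V|\leq s!\prod_i\big(\frac1s\sum_j|V_{ij}|^2\big)^{1/2}$.
\end{theor}

We need the following facts about the real Ginibre matrix.
On the real invariant plane of an eigenvalue $z=x+\ii y$ with $y>0$, it acts in a suitable orthonormal basis as
$\left(\begin{smallmatrix}x&\beta_1\\-\beta_2&x\end{smallmatrix}\right)$, where $\beta_1\geq\beta_2>0$ and $\beta_1\beta_2=y^2$.

\begin{theor}[\cite{EKS,Edelman}; see also \cite{BCD}]\label{th:ginibre}
The expected number of real eigenvalues of the real Ginibre matrix is $(1+o(1))\sqrt{2n/\pi}$.
In the upper half-plane, its eigenvalues have intensity
$$
\sqrt{2/\pi}\;y\,e^{y^2-x^2}\,{\rm erfc}(\sqrt2y)\sum_{j\leq n-2}|z|^{2j}/j!.
$$
Given $z$, the density of $\beta_1-\beta_2$ at $s>0$ is proportional to $se^{-s^2/2}/\sqrt{s^2+4y^2}$.
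\end{theor}

The intensity is at most $ye^{-x^2}\sum_{j\leq n-2}x^{2j}/j!$, and therefore
\begin{equation}\label{eq:strip}
\Exp N_G\{0<|\Im z|\leq\eta\}\leq C\sqrt n\,\eta^2,\qquad\eta>0.
\end{equation}

Finally, let $\Gamma$ consist of at most three columns of $G$. Gram--Schmidt orthogonalization gives $\Gamma=UR$,
where $U$ is a uniformly distributed orthonormal system and $R$ is upper triangular and independent of $U$. The event
\begin{equation}\label{eq:GS}
\|R-\sqrt n\,{\rm I}\|\leq\sqrt n/10
\end{equation}
has probability at least $1/2$, and on it the rows satisfy $\sqrt n|U_j|\leq2|\Gamma_j|$.
Hence every coordinatewise non-decreasing $f\geq0$ satisfies
\begin{equation}\label{eq:haar}
\Exp f(\sqrt n|U_1|,\dots,\sqrt n|U_n|)\leq2\,\Exp f(2|\Gamma_1|,\dots,2|\Gamma_n|).
\end{equation}

\section{A counting formula with a squared Jacobian}\label{s:KR}

In this section $A$ has a continuous density, so its spectrum is almost surely simple.
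We encode each eigenpair by a linear condition $AW=Y$, where $W$ is a frame.
Let $g$ be uniformly distributed on $S^{n-1}(\R)$ and independent of $A$.

\begin{definition}[Configurations]
A {\it configuration} $\omega$ is one of the following collections of data.
Each determines a number $z$, frames $W,H$, and a matrix $Y\in\F^{n\times d}$.
\begin{itemize}
\item[(I)] {\rm($\F=\C$)} A number $z\in\C$ and a unit vector $v$, up to phase. Here $W=H=v$ and $Y=zv$.
\item[(II)] {\rm($\F=\R$)} A frame $W$ and a real $2\times2$ matrix $\Lambda$ with eigenvalues $z,\bar z$, $\Im z>0$,
up to an orthogonal change of basis in $W$. Here $H=W$ and $Y=W\Lambda$.
\item[(III)] {\rm($\F=\R$)} Numbers $z,\delta,t\in\R$ and unit vectors $v,u,h\in\R^n$ with $u,h\perp v$,
up to a change of sign of $(v,\delta)$ or of $(u,\delta,t)$. Here
$$W=(v,u),\qquad H=(v,h),\qquad Y=(zv,\ zu+\delta v+th).$$
\end{itemize}
We call $\omega$ a {\it configuration of $A$} if $AW=Y$ and, for type {\rm III}, $h=P_v^\perp g/\|P_v^\perp g\|_2$.
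\end{definition}

For an eigenpair $(z,v)$, let $A_v$ be the operator $P_v^\perp(A-z)$ on $v^\perp$. It is invertible because $z$ is simple.
In type III, the equation $AW=Y$ forces $A_vu=th$, which determines $(u,\delta,t)$ up to sign.
Thus, almost surely, $A$ has exactly one configuration for each eigenvalue, with conjugate eigenvalues sharing one in type II.

Define
$$
N:=P_H^\perp(A-z):W^\perp\to H^\perp,\qquad J:=|\det N|,\qquad \M:=(A-z)P_W^\perp+\sqrt n\,HW^*.
$$
As a map from $W\oplus W^\perp$ to $H\oplus H^\perp$, the matrix $\M$ is block triangular with diagonal blocks $\sqrt n\,{\rm I}_d$ and $N$. Hence
\begin{equation}\label{eq:MN}
|\det\M|^2=n^dJ^2,\qquad s_{\min}(N)\geq s_{\min}(\M).
\end{equation}
For a configuration of $A$ of type I, II or III, suitable orthonormal bases in the domain and range of $A_v$ give, respectively,
\begin{equation}\label{eq:Av}
A_v=N,\qquad A_v=\begin{pmatrix}\bar z-z&*\\0&N\end{pmatrix},\qquad A_v=\begin{pmatrix}t&*\\0&N\end{pmatrix}.
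\end{equation}

Let $p_W^A$ be the density of $AW$. The expression $p^A_W(Y)\,\Exp[\,\cdot\mid AW=Y]$ always means
integration against the density of $A$ over the affine space $\{AW=Y\}$.

\begin{prop}\label{p:KR}
There is a measure $\mu$ on configurations, not depending on the distribution of $A$, such that for all measurable $f\geq0$,
$$
\Exp\sum_{\omega\text{ of }A}f(A,\omega)=\int p^A_W(Y)\,\Exp\big[f(A,\omega)J^2\mid AW=Y\big]\,\mu(d\omega).
$$
On type {\rm III}, $\mu$ is the product of $|t|\,dt$ and a measure in the other variables.
\end{prop}
\begin{proof}
Fix $g$. The configurations of each type, with $h$ determined by $v$ in type III,
form a manifold of real dimension $2n=\dim_\R\F^{n\times d}$.
Apply the area formula to the projection $(\omega,A)\mapsto A$ on the set $\{AW=Y\}$, using local choices of frames.
Differentiating the constraint gives $\dot AW=\dot Y-A\dot W$.
So the Jacobian of the projection equals that of $\omega\mapsto AW-Y$ with $A$ held fixed. We compute it for each type.

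In type I the derivative is $(\dot z,\dot v)\mapsto(A-z)\dot v-\dot zv$, where $\dot v\perp v$.
It is complex linear, and its real Jacobian is $J^2$.

In type II the derivative is $(\dot\Lambda,\dot W)\mapsto A\dot W-\dot W\Lambda-W\dot\Lambda$, where $W^*\dot W=0$.
Its Jacobian is that of $\dot W\mapsto P_W^\perp A\dot W-\dot W\Lambda$. Diagonalizing $\Lambda$, we get $\det N\,\overline{\det N}=J^2$.

In type III the first column of $AW-Y$ depends only on $(z,v)$, and has Jacobian $|\det A_v|=|t|J$.
For fixed $(z,v)$, the derivative of the second column is $(\dot\delta,\dot t,\dot u)\mapsto(A-z)\dot u-\dot\delta v-\dot th$,
where $\dot u\in W^\perp$. It has Jacobian $J$, so the total Jacobian is $|t|J^2$.
We include the factor $|t|$ in $\mu$ and average over $g$, which makes $h$ uniform on the unit sphere of $v^\perp$.
\end{proof}

Let
$$
\nu(d\omega):=p_W^G(Y)\,\Exp[J^2\mid GW=Y]\,\mu(d\omega)
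$$
be the intensity of the configurations of $G$. Its total mass is at most $n$.
It is invariant under $(W,Y,H)\mapsto(OW,OY,OH)$, where $O$ is orthogonal in the real case and unitary in the complex case.

\section{Weak delocalization and arithmetic structure of frames}\label{s:apriori}

\begin{definition}
A configuration is {\it regular} if $|z|,\|Y\|\leq L\sqrt n$ and
$$
\max_j|Y_j|\leq n^\varepsilon,\qquad \max_j|W_j|\leq n^{-1/25},\qquad \LCD(W)\geq e^{3n^\varepsilon}.
$$
\end{definition}

The known sup-norm bounds for eigenvectors do not suffice here, since we must control all vectors in the span of $W$.

\begin{prop}\label{p:regular}
Suppose that $\xi$ has a continuous density. With overwhelming probability, all configurations of $A$ are regular.
\end{prop}
\begin{proof}
With overwhelming probability we have $\|A\|\leq L\sqrt n$, $\|g\|_\infty\leq n^{\varepsilon-1/2}$, and
$|\langle g,v\rangle|\leq1/2$ for all unit eigenvectors $v$.
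Then every configuration of $A$ satisfies $|z|,\|Y\|\leq L\sqrt n$ and
\begin{equation}\label{eq:inv}
AW=W\Lambda+g\ell,\qquad \|\Lambda\|,\|\ell\|\leq C\sqrt n,
\end{equation}
for some $\ell\in\F^{1\times d}$ and some $\Lambda\in\F^{d\times d}$ whose eigenvalues lie in $\{z,\bar z\}$.
We fix $g$ and prove the three remaining bounds for all solutions of \eqref{eq:inv}, on the event $\|A\|\leq L\sqrt n$.
In the first two steps it is enough to treat $j=1$.

\smallskip
{\it Step 1: the rows of $Y=AW$.}
Write $A=\left(\begin{smallmatrix}a_{11}&q\\r&\widetilde A\end{smallmatrix}\right)$,
and let $\tilde x$ denote a vector $x$ with its first coordinate removed.
By Schur's theorem applied to $\Lambda$, the complex span of $W$ has an orthonormal basis $x,y$ with
$$
(A-z_1)x\in\C g,\qquad (A-z_2)y\in\beta x+\C g,\qquad |z_1|,|z_2|,|\beta|\leq C\sqrt n.
$$
(If $d=1$, omit everything concerning $y$.) Approximate $z_1,z_2$ by points $\zeta_1,\zeta_2$ of a fixed $n^{-3}$--net of polynomial size, and put
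$$
E_0:=\spn\{r,\tilde g\},\quad E_1:=\mathcal R(\widetilde A-\zeta_1,n^{-1/2},E_0),\quad E_2:=\mathcal R(\widetilde A-\zeta_2,n^{-1/2},E_0+E_1).
$$
By \eqref{eq:R}, $\dist(\tilde x,E_1)\leq n^{-5/2}$, and then $\dist(\tilde y,E_2)\leq Cn^{-3/2}$.

For fixed $\zeta_1,\zeta_2$, the space $E_1+E_2$ is independent of $q$.
By Lemmas~\ref{l:count} and~\ref{l:HW}, with overwhelming probability it has dimension at most $Cn^\varepsilon$
and the functional $q$ has norm at most $Cn^{\varepsilon/2}$ on it, simultaneously for all $\zeta_1,\zeta_2$.
We may also assume $|a_{11}|\leq n^{\varepsilon/2}$.
Then the first coordinates of $Ax$ and $Ay$ have modulus at most $Cn^{\varepsilon/2}$, so $|Y_1|\leq n^\varepsilon$.

\smallskip
{\it Step 2: the rows of $W$.}
By Step~1 and \eqref{eq:inv}, $|W_1\Lambda|\leq Cn^\varepsilon$.
If $|z|\geq n^{1/3}$, then $\|\Lambda^{-1}\|\leq C\sqrt n/|z|^2\leq Cn^{-1/6}$, and the bound on $W_1$ follows.

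Suppose that $|z|<n^{1/3}$. By the Cayley--Hamilton theorem, $\|\Lambda^2\|\leq Cn^{5/6}$.
Let $x=Wp$ be a unit vector, and put $x':=W\Lambda p$. Then
$$
Ax-x'\in\F g,\qquad |x'_1|\leq Cn^\varepsilon,\qquad \dist(Ax',\F g)\leq Cn^{5/6}.
$$
Let $A_0$ be $A$ with its first column $X$ replaced by zero.
We get $\dist(A_0x',\F g)\leq Cn^{5/6}$, so by \eqref{eq:R}
\begin{equation}\label{eq:AxE}
\dist(Ax,E)\leq Cn^{5/12},\qquad\text{where }E:=\mathcal R(A_0,n^{5/12},\F g)+\F g.
\end{equation}
By Lemma~\ref{l:count} and interlacing, with overwhelming probability $\dim E\leq m/2$, where $m:=\lceil Cn^{11/12}\rceil$.

We now use a test projection, as in \cite{RVsup,NV,LT}.
Partition $\{2,\dots,n\}$ into fixed blocks $I$ of sizes between $m$ and $2m$, and let $A_I$ be the corresponding columns of $A$.
For each block, choose a subspace $F_I$ of dimension $|I|$ that is orthogonal to the columns outside $I\cup\{1\}$ and depends only on them.
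Put $F_I':=F_I\cap E^\perp$. This space is independent of $X$ and has dimension at least $m/2$.
By Lemma~\ref{l:HW}, with overwhelming probability
$$\|P_{F_I}A_I\|\leq C\sqrt m\quad\text{and}\quad\|P_{F'_I}X\|_2\geq c\sqrt m\qquad\text{for all blocks }I.$$
Some block satisfies $\|x_I\|_2\leq C\sqrt{m/n}$. Projecting $Ax$ onto the corresponding $F_I'$ and using \eqref{eq:AxE}, we obtain
$$c\sqrt m\,|x_1|\leq Cn^{5/12}+Cm/\sqrt n\leq Cn^{5/12}.$$
Thus $|W_1|\leq Cn^{-1/24}\leq n^{-1/25}$.

\smallskip
{\it Step 3: the least common denominator.}
We follow the level set argument of \cite{RVLO}.
If $\max_j|W_j|\leq n^{-1/25}$, then $\LCD(W)\geq n^{1/25}/2$, because shorter vectors in $W$ have all coordinates of modulus at most $1/2$.
Fix $D\in[n^{1/25}/2,e^{3n^\varepsilon}]$, put $\eta:=n^\varepsilon/D$, and consider the frames with $D\leq\LCD(W)<2D$.

For a fixed such frame and any $y\in\R^2$, Fourier inversion and Lemma~\ref{l:char} give
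$$
\Exp e^{-|\Sigma-y|^2/2\eta^2}\leq\frac{\eta^2}{2\pi}\int_{\R^2}|\Exp e^{\ii\langle r,\Sigma\rangle}|\,e^{-\eta^2|r|^2/2}\,dr
\leq C\eta^2+Ce^{-cn^{2\varepsilon}}\leq C\eta^2.
$$
By independence of the rows and Markov's inequality, every fixed $Y'$ satisfies
\begin{equation}\label{eq:sb}
\Prob\{\|AW-Y'\|_{HS}\leq C\eta\sqrt n\}\leq(C'\eta)^{2n}.
\end{equation}

A change of basis in $W$ preserves the form of \eqref{eq:inv}.
We may therefore assume that the first column of $W$ is within $2\eta$ of $q/\|q\|_2$ for some $q\in\mathcal Z$ with $0<\|q\|_2\leq3D$.
Counting lattice points, we see that this family of frames contains a $C\eta$--net of size at most
$(C+CD/\sqrt n)^{2n}$ in the complex case and $(C+CD/\sqrt n)^n(C/\eta)^n$ in the real case.
The pairs $(\Lambda,\ell)$ have an $\eta\sqrt n$--net of size at most $(C/\eta)^6$.
A solution of \eqref{eq:inv} implies the event in \eqref{eq:sb}, with $Y'=W\Lambda+g\ell$, for some elements of these nets.
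This has probability at most
$$(C/\eta)^6\,(C\eta+Cn^{\varepsilon-1/2})^n\leq e^{-n}.$$
Summing over dyadic values of $D$ completes the proof.
\end{proof}

\section{A local limit theorem for one row}\label{s:llt}

Put $\sigma:=e^{-n^\varepsilon}$. We call $\xi$ {\it smoothed} if it is the sum of two independent variables,
one of which is $N(0,\sigma^2)$. In this section and the next, $\xi$ is smoothed and $\omega$ is a fixed regular configuration. Set
$$
\kappa:=\Exp\xi^3,\qquad \Delta:=\sum_j|W_j|^4\in[n^{-1},2n^{-2/25}],\qquad \mom_p(W):=\sum_jW_j^{\otimes p}.
$$
We will measure the deviation from the Gaussian case by
$$
\Err(\omega):=\Delta\sum_i(1+|Y_i|)^8+|\mom_3(W)|\big(|\mom_3(Y)|+|\mom_1(Y)|\big)+\frac1n|\mom_1(W)|\,|\mom_1(Y)|.
$$
Note that $\Err\geq1$. Lemma~\ref{l:err} will show that $\Err$ is typically bounded.

The next lemma is proved by the classical saddle point method \cite{Daniels}.
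That arithmetically unstructured weights allow errors of order $\Delta$ in the central limit theorem was observed by Klartag and Sodin \cite{KS}.

\begin{lemma}\label{l:llt}
Let $p$ be the density of the sum $\Sigma$ in \eqref{eq:S}, and let $\varphi$ be the standard Gaussian density on $\R^2$.
Let $|y|\leq2n^\varepsilon$. Then
\begin{equation}\label{eq:dens}
\frac{p(y)}{\varphi(y)}=1+\frac\kappa6\sum_k\big(\langle y,w_k\rangle^3-3|w_k|^2\langle y,w_k\rangle\big)+O\big((1+|y|)^6\Delta\big).
\end{equation}
Further, let $\Phi=\sum_ka_k\xi_k$, where $a$ is a real unit vector with $\sum_ka_kw_k=0$. Then
\begin{align}
|\Exp[\Phi\mid\Sigma=y]|&\leq C(1+|y|)^2\sqrt\Delta,\label{eq:mean}\\
\Exp[\Phi^2\mid\Sigma=y]&\leq\sum_ka_k^2\Big(1+\kappa\langle y,w_k\rangle+C(1+|y|)^4(|w_k|^2+\Delta)\Big).\label{eq:var}
\end{align}
\end{lemma}
\begin{proof}
Write $s=y+\ii r$ with $r\in\R^2$, and extend $\langle\cdot,\cdot\rangle$ bilinearly.
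Thanks to the Gaussian component of $\xi$, Fourier inversion is valid at every point. For $j=0,1,2$ it gives
$$
p(y)\,\Exp[\Phi^j\mid\Sigma=y]=\frac1{(2\pi)^2}\int_{\R^2}e^{-\langle s,y\rangle}\,\Exp\big[\Phi^je^{\langle s,\Sigma\rangle}\big]\,dr.
$$
The function $\psi(\zeta):=\log\Exp e^{\zeta\xi}$ is analytic for $|\zeta|\leq c$, where
$\psi(\zeta)=\zeta^2/2+\kappa\zeta^3/6+O(|\zeta|^4)$, with the corresponding expansions for $\psi'$ and $\psi''$.

First let $|r|\leq n^\varepsilon$, so that $\langle s,w_k\rangle=o(1)$ for all $k$. Then
$$
e^{-\langle s,y\rangle}\Exp e^{\langle s,\Sigma\rangle}=e^{-|y|^2/2-|r|^2/2+R(s)},\qquad
R(s)=\frac\kappa6\sum_k\langle s,w_k\rangle^3+O(|s|^4\Delta).
$$
Since $\sum_k|w_k|^3\leq2\sqrt\Delta$, we also have $|R(s)|\leq C|s|^3\sqrt\Delta=o(1)$.
Put $F_j(s):=\Exp[\Phi^je^{\langle s,\Sigma\rangle}]/\Exp e^{\langle s,\Sigma\rangle}$. Using $\sum_ka_kw_k=0$, we get
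\begin{align*}
F_1(s)&=\sum_ka_k\psi'(\langle s,w_k\rangle)=O(|s|^2\sqrt\Delta),\\
F_2(s)&=F_1(s)^2+\sum_ka_k^2\psi''(\langle s,w_k\rangle)=\sum_ka_k^2\big(1+\kappa\langle s,w_k\rangle+O(|s|^2|w_k|^2+|s|^4\Delta)\big).
\end{align*}

Now let $|r|>n^\varepsilon$. Expanding $\Phi^j$, we bound the integrand by $Cn\varphi(y)$ times the largest product of the numbers
$|\phi_{\langle y,w_k\rangle}(\langle r,w_k\rangle)|$ with at most two factors omitted.
For $|r|\leq\sigma^{-2}$, this product is at most $Ce^{-cn^{2\varepsilon}}$ by Lemma~\ref{l:char}.
For larger $|r|$, it is at most $e^{-\sigma^2|r|^2/4}$, since $|\phi_\theta(t)|\leq e^{-\sigma^2t^2/2}$.
So this region contributes at most $n^{-2}\varphi(y)$, and
\begin{equation}\label{eq:saddle}
\frac{p(y)}{\varphi(y)}\,\Exp[\Phi^j\mid\Sigma=y]=\int_{|r|\leq n^\varepsilon}F_j(s)e^{R(s)}\varphi(r)\,dr+O(n^{-2}).
\end{equation}
When integrating polynomials in $s$ of bounded degree, we may extend the integral to $\R^2$ at a negligible cost.

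For $j=0$, use $e^R=1+R+O(|s|^6\Delta)$ and
$\int\langle s,w\rangle^3\varphi(r)\,dr=\langle y,w\rangle^3-3|w|^2\langle y,w\rangle$.
This gives \eqref{eq:dens}, and in particular $p(y)/\varphi(y)=1+o(1)$.
The case $j=1$ then gives \eqref{eq:mean}.

For $j=2$, divide \eqref{eq:saddle} by the same identity for $j=0$.
The part $\sum_ka_k^2(1+\kappa\langle y,w_k\rangle)$ of $F_2$ does not depend on $r$, so it is reproduced up to $O(n^{-2})$.
The error terms in $F_2$ are of the size allowed in \eqref{eq:var}. For the remaining terms, symmetry of $\varphi$ gives
$$
\Big|\int_{|r|\leq n^\varepsilon}\langle r,w_k\rangle e^{R}\varphi\,dr\Big|
=\Big|\int_{|r|\leq n^\varepsilon}\langle r,w_k\rangle(e^{R}-1)\varphi\,dr\Big|\leq C(1+|y|)^3|w_k|\sqrt\Delta.
$$
Since $|w_k|\sqrt\Delta\leq|w_k|^2+\Delta$, this proves \eqref{eq:var}.
\end{proof}

Apply \eqref{eq:dens} with $y=\sqrt{2/d}\,Y_i$, use $1+x\leq e^x$, and multiply over $i$.
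The terms containing $\kappa$ add up to contractions of $\sum_kw_k^{\otimes3}$ with $\mom_3(Y)$ and $\mom_1(Y)$,
and $|\sum_kw_k^{\otimes3}|\leq2|\mom_3(W)|$. Hence
\begin{equation}\label{eq:densratio}
p_W^A(Y)\leq e^{C\Err(\omega)}\,p_W^G(Y).
\end{equation}

\section{The conditional second moment of the determinant}\label{s:det}

We now compare the second factors in the counting formula.
The term $1/n$ in the statement will be used to show that eigenpairs are well conditioned.

\begin{prop}\label{p:det}
If $\xi$ is smoothed and $\omega$ is regular, then
$$
\Exp\big[\det(\M\M^*+1/n)\mid AW=Y\big]\leq e^{C\Err(\omega)}\,n^d\,\Exp[J^2\mid GW=Y].
$$
\end{prop}
\begin{proof}
Denote the left-hand side by $\mathcal D$. We condition on $AW=Y$; the rows $X_i$ of $A$ remain independent. Put
$$b_i:=(1+|Y_i|)^4,\qquad\lambda_j:=|W_j|^2+\Delta.$$
By regularity, $b_i\lambda_j=o(1)$. Since $\|\lambda\|_2\leq2\sqrt n\Delta$ and $\|b\|_2\geq\sqrt n$, we also have
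\begin{equation}\label{eq:bl}
\|b\|_2\|\lambda\|_2\leq2\Delta\|b\|_2^2\leq2\Err.
\end{equation}

{\it Step 1: reduction to independent entries.}
Let $a\in\C^n$ satisfy $W^*a=0$. Lemma~\ref{l:llt}, applied to the real and imaginary parts of $X_ia$, gives
$$
|\Exp X_ia|\leq C\sqrt{b_i\Delta}\,\|a\|_2,\qquad \Exp|X_ia|^2\leq\sum_j\big(1+\langle QY_i,W_j\rangle+Cb_i\lambda_j\big)|a_j|^2.
$$
Here $Q$ is a real $2\times2$ matrix with $\|Q\|\leq C$, depending only on $\kappa$ and $\F$. By the first bound,
$$
M:=\Exp\M=M_0+M_1,\qquad M_0:=-zP_W^\perp+\sqrt nHW^*,\qquad \|M_1\|_{HS}^2\leq C\Delta\sum_ib_i\leq\min(C\Err,n).
$$

Write the right-hand side of the second bound as $\langle(1+D)a,a\rangle$ with $D$ diagonal.
Then $\|D\|\leq1/2$ and $D_{jj}^2\leq Cb_i\lambda_j$, so $\|DW\|^2\leq Cb_i\Delta$.
For any $p\in\C^n$, put $a:=P_W^\perp p$ and $p':=p-a$. We have
$$
\langle(1+D)p,p\rangle-\langle(1+D)a,a\rangle\geq\tfrac12\|p'\|_2^2-2\|DW\|\|p'\|_2\|a\|_2\geq-Cb_i\Delta\|p\|_2^2.
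$$
Let $G$ be independent of $A$, and let $R_i$ be the $i$--th row of $\M+n^{-1/2}G$. Since $1/n\leq\Delta$, it follows that
$$
\Exp|R_ip-\Exp R_ip|^2\leq\sum_jV_{ij}|p_j|^2,\qquad V_{ij}:=1+\langle QY_i,W_j\rangle+Cb_i\lambda_j.
$$
The determinant is linear in each row. So its second moment can only increase if we replace the rows, one at a time,
by rows with the same means and with independent entries of variances $V_{ij}$. By \eqref{eq:gaussdet} and \eqref{eq:per},
$$
\mathcal D\leq\sum_{|S|=|T|}\per(V_{S,T})\,|\det M_{S^c,T^c}|^2.
$$

{\it Step 2: the permanents.}
Write $s:=|S|=|T|$, $Y(S):=\sum_{i\in S}Y_i$ and $W(T):=\sum_{j\in T}W_j$. Put
$$f(S,T):=s^{-1}\langle QY(S),W(T)\rangle,$$
with $f=0$ if $s=0$. We have $V_{ij}^2\leq1+2\langle QY_i,W_j\rangle+Cb_i\lambda_j$
and $s^{-1}\sum_{S\times T}b_i\lambda_j\leq\|b\|_2\|\lambda\|_2$.
Theorem~\ref{th:CLL} and \eqref{eq:bl} therefore give $\per(V_{S,T})\leq s!\,e^{f(S,T)+C\Err}$.
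Since $s!\leq C\int_{s+1}^{2s+2}x^se^{-x}dx$, we obtain
\begin{equation}\label{eq:Z}
\mathcal D\leq e^{C\Err}\int_1^\infty e^{-x}Z(x)\,dx,\qquad
Z(x):=\sum_{S,T:\ s+1\leq x\leq2s+2}x^se^{f(S,T)}|\det M_{S^c,T^c}|^2.
\end{equation}

Suppose that $x+|z|^2<n/10$. By the Cauchy--Schwarz inequality, $|f|\leq C\sqrt n$.
Also $\|M\|_{HS}\leq\sqrt n(|z|+C)$. By \eqref{eq:CB} and the inequality between arithmetic and geometric means,
\begin{equation}\label{eq:Zsmall}
Z(x)\leq e^{C\sqrt n}\big(x+\|M\|_{HS}^2/n\big)^n\leq(n/8)^n\leq(n-2)!.
\end{equation}

{\it Step 3: averaging over $S$ and $T$.}
Now let $x\geq1$ and $x+|z|^2\geq n/10$. We claim that
\begin{equation}\label{eq:Zmain}
Z(x)\leq e^{C\Err}\det B_0,\qquad B_0:=M_0M_0^*+x.
\end{equation}
Put $\beta:=x/(x+|z|^2)\leq\min(1,10x/n)$, and center the sums by setting
$$Y^\circ(S):=Y(S)-\beta\mom_1(Y),\qquad W^\circ(T):=W(T)-\beta\mom_1(W).$$
Then
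$$
sf=\langle QY^\circ(S),W(T)\rangle+\beta\langle Q\mom_1(Y),W^\circ(T)\rangle+\beta^2\langle Q\mom_1(Y),\mom_1(W)\rangle.
$$
In the terms of $Z(x)$ with $s\geq1$ we have $s\geq x/4$. So $\beta/s\leq40/n$ and $|W(T)|/s\leq C\alpha$,
where $\alpha:=\min(x^{-1/2},n^{-1/25})$. Also $|\mom_1(Y)|\leq Cn$. Hence
$$
f(S,T)\leq C\alpha|Y^\circ(S)|+C|W^\circ(T)|+C\Err.
$$
Use $e^{a+b}\leq e^{2a}+e^{2b}$, and $e^{|y|}\leq\sum_{\pm}(e^{\pm2y_1}+e^{\pm2y_2})$ for $y\in\R^2$.
We find that $e^{f-C\Err}$ is bounded by a sum of eight terms of the form
$$
\exp\Big(\sum_{i\in S}q_i-\beta\sum_{i\leq n}q_i\Big)\qquad\text{or}\qquad\exp\Big(\sum_{i\in T}q_i-\beta\sum_{i\leq n}q_i\Big).
$$
Here $q_i$ is a fixed coordinate of $\pm C\alpha Y_i$ or of $\pm CW_i$.
In both cases $\|q\|_\infty\leq1$ and $\beta\|q\|_2^2\leq C$.

Consider a term of the first form, and drop the restriction on $s$. By \eqref{eq:CB}, its contribution to $e^{-C\Err}Z(x)$ is at most
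$$
e^{-\beta\sum_iq_i}\det B,\qquad B:=MM^*+x\diag(e^{q_i}).
$$
By concavity of $\log\det$, we have $\det B\leq\det B_0\cdot\exp\tr\big(B_0^{-1}(B-B_0)\big)$.
All but at most three eigenvalues of $M_0M_0^*=|z|^2P_W^\perp+nP_H$ equal $|z|^2$.
Therefore $xB_0^{-1}-\beta{\rm I}$ has rank at most three and norm at most one, and $\|B_0^{-1}M_0\|_{HS}^2\leq\tr B_0^{-1}\leq13$.
It follows that
\begin{align*}
\tr\big(B_0^{-1}(B-B_0)\big)&\leq\beta\sum_i(e^{q_i}-1)+C+C\|M_1\|_{HS}+\|M_1\|_{HS}^2\\
&\leq\beta\sum_iq_i+\beta\|q\|_2^2+C\Err.
\end{align*}
So the contribution is at most $e^{C\Err}\det B_0$.
Terms of the second form are treated in the same way with $M^*$ in place of $M$,
since $M_0^*M_0$ has the same eigenvalues as $M_0M_0^*$. This proves \eqref{eq:Zmain}.

\smallskip
{\it Step 4: the Gaussian value.}
Let $\gamma:=1$ in types I and II, and $\gamma:=|\langle u,h\rangle|$ in type III.
The map $P_H^\perp:W^\perp\to H^\perp$ has singular values $1,\dots,1,\gamma$.
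For the matrix $G$ conditioned on $GW=Y$, the operator $N$ is a Ginibre matrix of size $n-d$ minus $z$ times this map.
By \eqref{eq:gaussdet},
\begin{equation}\label{eq:GJ}
\Exp[J^2\mid GW=Y]=\int_0^\infty e^{-x}\Pi(x)\,dx\geq(n-2)!,
\end{equation}
where $\Pi(x):=(x+|z|^2)^{n-d-1}(x+\gamma^2|z|^2)$.

In types I and II we have $\det B_0=(x+n)^d\Pi(x)$.
In type III, $M_0M_0^*$ has the eigenvalue $n$ on $v$, and its restriction to a plane in $v^\perp$ containing $u$ and $h$
has trace $z^2+n$ and determinant $n\gamma^2z^2$. Thus
$$
\det B_0=(x+n)(x+z^2)^{n-3}\big(x^2+(z^2+n)x+n\gamma^2z^2\big)\leq(x+n+z^2)^2\,\Pi(x).
$$
In all types, then, $\det B_0\leq(x+Cn)^d\Pi(x)$.
The polynomial $\Pi$ has non-negative coefficients and degree at most $n$. Integrating term by term, we get
$$\int_0^\infty e^{-x}\det B_0\,dx\leq Cn^d\int_0^\infty e^{-x}\Pi(x)\,dx.$$
Together with \eqref{eq:Z}--\eqref{eq:GJ}, this proves the proposition.
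\end{proof}

\section{Eigenvectors of non-Hermitian matrices}\label{s:proofs}

\subsection{Comparison with the Ginibre matrix. Proof of Theorem~D}

We first show that configurations with large $\Err$ are negligible.

\begin{lemma}\label{l:err}
There is $C_0=C_0(K)$ such that, for every fixed $C_1>0$ and all large $n$,
$$
\int_{\{\omega\text{ regular},\ \Err(\omega)>C_0\}}e^{C_1\Err}\,d\nu\leq e^{-n^{1/5}}.
$$
\end{lemma}
\begin{proof}
Fix a configuration with $\|Y\|\leq L\sqrt n$, and let $\omega$ be its image under a uniformly random orthogonal or unitary matrix.
The measure $\nu$ is invariant and has mass at most $n$. By the Cauchy--Schwarz inequality, it suffices to prove that
\begin{equation}\label{eq:two}
\Prob\{\Err(\omega)>C_0\}\leq Ce^{-cn^{1/4}},\qquad
\Exp\big[{\bf 1}_{\{\omega\text{ regular}\}}e^{2C_1\Err(\omega)}\big]\leq e^{Cn^{20\varepsilon}}.
\end{equation}

The columns of $W$ and $Y$ are fixed linear combinations of a uniformly distributed orthonormal system $U$ of at most three vectors.
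The coefficients are $O(1)$ for $W$ and $O(\sqrt n)$ for $Y$. We regard the rows $U_j$ as real vectors.
By \eqref{eq:haar} and Gaussian concentration for the $\ell_8$--norm,
we have $\sum_j(\sqrt n|U_j|)^8\leq Cn$ except with probability $Ce^{-cn^{1/4}}$.
On this event, H\"older's inequality gives $\sum_j|U_j|^4\leq C/n$ and $\sum_j|U_j|^6\leq C/n^2$.
The distribution of $U$ is invariant under sign changes of its rows. So Hoeffding's inequality gives
$$|\mom_1(U)|\leq n^{1/4},\qquad|\mom_3(U)|\leq n^{-3/4}$$
outside a further event of probability $Ce^{-c\sqrt n}$.
Then $|\mom_1(Y)|+|\mom_3(Y)|\leq Cn^{3/4}$, and all three terms of $\Err$ are bounded. This is the first estimate in \eqref{eq:two}.

For regular $\omega$ we have $\Err\leq Cn^{8\varepsilon}(n\Delta+n|\mom_3(W)|+|\mom_1(W)|)$.
Let $I:=\{j:\sqrt n|W_j|>n^\varepsilon\}$. Since $|W_j|\leq n^{-1/25}$ and $8\varepsilon<1/25$, we get
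$$
2C_1\Err\leq\frac1{20}\sum_{j\in I}n|W_j|^2+Cn^{10\varepsilon}
+Cn^{8\varepsilon}\Big(n\Big|\sum_{j\notin I}W_j^{\otimes3}\Big|+|\mom_1(W)|\Big).
$$
We bound the exponential moment of the right-hand side without assuming regularity. First average over the signs of the rows.
Since $n^2\sum_{j\notin I}|W_j|^6\leq2n^{4\varepsilon}$ and $\sum_j|W_j|^2\leq2$,
the last term contributes a factor of at most $e^{Cn^{20\varepsilon}}$.
By \eqref{eq:haar}, the first term then contributes at most
$$
2\Big(\Exp\exp\big(\tfrac15|\Gamma_1|^2{\bf 1}_{\{2|\Gamma_1|>n^\varepsilon\}}\big)\Big)^n\leq2\big(1+Ce^{-cn^{2\varepsilon}}\big)^n\leq3.
$$
This proves the second estimate.
\end{proof}

\begin{proof}[Proof of Theorem~D]
Let $\widehat A:=\sqrt{1-\sigma^2}A+\sigma G$, where $G$ is independent of $A$.
This matrix is built from a smoothed $(K+1)$--subgaussian variable, so the preceding sections apply to it.
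Combine Proposition~\ref{p:KR} with \eqref{eq:MN}, \eqref{eq:densratio}, Proposition~\ref{p:det} and Lemma~\ref{l:err}.
For every measurable $f$ with $0\leq f\leq2$, we get
\begin{equation}\label{eq:dom}
\Exp\sum_{\text{regular }\omega\text{ of }\widehat A}f(\omega)\leq\int_{\{\omega\text{ regular}\}}fe^{C\Err}\,d\nu\leq C\int f\,d\nu+2e^{-n^{1/5}}.
\end{equation}
Let $f(\omega)$ count the eigenvalues encoded by $\omega$ that have an eigenpair in $\mathcal B^+$. By Proposition~\ref{p:regular},
\begin{equation}\label{eq:domhat}
\Exp N_{\widehat A}(\mathcal B^+)\leq C\,\Exp N_G(\mathcal B^+)+e^{-cn^\varepsilon}.
\end{equation}

Next we show that the eigenpairs of $\widehat A$ are well conditioned. Put $\eta:=\sigma^{1/10}$.
If $s_{\min}(\M)\leq\eta$, then $|\det\M|^2\leq n\eta^2\det(\M\M^*+1/n)$.
So the argument that gave \eqref{eq:dom} bounds the expected number of regular configurations with $s_{\min}(\M)\leq\eta$ by $Cn^2\eta^2$.

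By \eqref{eq:strip}, the configurations of type II with $\Im z\leq\eta$ have $\nu$--measure at most $C\sqrt n\,\eta^2$.
In type III, Proposition~\ref{p:KR} and \eqref{eq:GJ} show that the density of $\nu$ depends on $t$ only through the factor
$|t|\exp(-t^2/2-tz\langle u,h\rangle)$. Comparing the ranges $|t|\leq\eta$ and $|t|\leq1/n$, we get
$$\nu\{|t|\leq\eta,\ |z|\leq L\sqrt n\}\leq Cn(n\eta)^2.$$
By \eqref{eq:dom} and Proposition~\ref{p:regular}, with overwhelming probability $\widehat A$ has no configuration of any of these three kinds.
We may also assume that $\|A\|,\|\widehat A\|\leq C\sqrt n$ and that $B:=A-\widehat A$ satisfies $\|B\|\leq\eta^9$.

On this event, \eqref{eq:MN} and \eqref{eq:Av} give $\|\widehat A_v^{-1}\|\leq C\sqrt n\,\eta^{-2}\leq\eta^{-3}$
for every eigenpair $(z,v)$ of $\widehat A$. In particular, the eigenvalues of $\widehat A$ are $\eta^3$--separated. The map
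$$
p\mapsto\widehat A_v^{-1}\big((v^*Bv+v^*Ap)\,p-P_v^\perp B(v+p)\big)
$$
is a contraction of the ball of radius $2\eta^6$ in $v^\perp$ into itself.
At its fixed point, $v+p$ is an eigenvector of $A$ with eigenvalue $z+v^*Bv+v^*Ap$.
Thus $A$ has an eigenpair within $\eta^5$ of $(z,v)$.

The $n$ eigenvalues obtained in this way are distinct, so they exhaust the spectrum of $A$, and all are simple.
In the real case, real eigenvalues stay real because the construction can be carried out over $\R$.
Non-real ones stay non-real because $|\Im z|>\eta$.
Hence $N_A(\mathcal B)\leq N_{\widehat A}(\mathcal B^+)$ with overwhelming probability, if $\mathcal B^+$ is defined with $c=\varepsilon/2$.
Since $N_A\leq n$, the theorem follows from \eqref{eq:domhat}.
\end{proof}

\subsection{Proof of Theorems~A,~B and~C}

\begin{proof}
We start with the Gaussian estimates. In the real case, $\nu$ is orthogonally invariant.
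So, given $z$ and $\rho=\rho(v)$, an eigenvector is distributed up to phase as $\sqrt{1-\rho^2}\,a+\ii\rho b$,
where $(a,b)$ is a uniformly random frame. Here $\rho=0$ for real $z$.
In the complex case the eigenvector is uniform on the sphere, and in the formulas below we put $\rho=1$.

The event \eqref{eq:GS} is independent of the eigenvector and has probability at least $1/2$.
On it, the numbers $\sqrt n|v_j|$ are within absolute constant factors of
$$Z_j:=|\gamma_j|+\rho|\gamma'_j|,$$
where the $\gamma_j,\gamma_j'$ are independent standard real Gaussians. For $s>0$,
$$c\min(1,s,s^2/\rho)\leq\Prob\{Z_1\leq s\}\leq C\min(s,s^2/\rho).$$
At least $k$ of the $Z_j$ lie in $[0,s]$ with probability at most $(en\Prob\{Z_1\leq s\}/k)^k$. Hence
\begin{equation}\label{eq:low}
\Prob\Big\{v^*_{n-k+1}\leq\frac{tk}{n^{3/2}}\Big\}\leq(Ct)^k,\qquad
\Prob\Big\{v^*_{n-k+1}\leq\frac{t\sqrt{\rho k}}{n}\Big\}\leq(Ct)^{2k}.
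\end{equation}
If $k\leq n/2$ and $s=C(k/n+\sqrt{\rho k/n})$ with $C$ large, then $\Prob\{Z_1\leq s\}\geq3k/(2n)$. By Chernoff's inequality,
\begin{equation}\label{eq:up}
\Prob\Big\{v^*_{n-k+1}\geq C\Big(\frac{k}{n^{3/2}}+\frac{\sqrt{\rho k}}n\Big)\Big\}\leq2e^{-ck}.
\end{equation}

For each assertion, we apply Theorem~D to the set $\mathcal B$ of exceptional pairs.
Let $\eta=e^{-n^c}$ be the radius in the definition of $\mathcal B^+$.
The functions $v^*_{n-k+1}$ and $\rho(v)$ are $1$--Lipschitz.

In Theorems~A and~B, passing to $\mathcal B^+$ increases $t$ by at most $n^{3/2}\eta$.
The matrix $G$ has $n$ eigenvalues, and in the real case at most $C\sqrt n$ of them are real on average.
Both theorems now follow from \eqref{eq:low} and the inequality $(a+b)^k\leq(2a)^k+(2b)^k$, after adjusting the constants.

In Theorem~C(i), passing to $\mathcal B^+$ changes only the constants in the two bounds.
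The assertion follows from \eqref{eq:up} and from \eqref{eq:low} with a small constant $t$, by summing over $k\geq m$.

For (ii) and (iii) we use the notation of Theorem~\ref{th:ginibre}.
In the basis chosen there, the eigenvector is proportional to $(\sqrt{\beta_1},\ii\sqrt{\beta_2})$, and $\beta_2\leq y$. So
\begin{equation}\label{eq:rho}
\rho(v)=\sqrt{\frac{\beta_2}{\beta_1+\beta_2}}\geq\frac{y}{\sqrt2\,\beta_1}\geq\frac{y}{\sqrt2\,(y+\beta_1-\beta_2)}.
\end{equation}
Since $\beta_1\leq\|G\|$, it follows from \eqref{eq:strip} that the expected number of non-real eigenvalues of $G$ with
$\min(\rho(v),|\Im z|)<\sqrt\eta$ is at most $Cn^{3/2}\eta+e^{-cn}$. We absorb these in the additive error.
For all other non-real eigenpairs, a displacement by $\eta$ changes $\rho(v)$ and $\Im z$ by factors $1+o(1)$.

In (ii), passing to $\mathcal B^+$ therefore replaces $t$ by at most $2t+n\sqrt\eta$, and \eqref{eq:low} applies.
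In (iii), the remaining eigenpairs of $G$ in $\mathcal B^+$ satisfy $\rho(v)<y/(2(y+s))$, where $y=|\Im z|$.
By \eqref{eq:rho}, they have $\beta_1-\beta_2>s$.
By Theorem~\ref{th:ginibre}, the conditional density of $\beta_1-\beta_2$ is $xe^{-x^2/2}$ times a decreasing function of $x$.
So this event has conditional probability at most $e^{-s^2/2}$, which proves (iii).
\end{proof}

\end{document}
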